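\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{vthm}{Theorem}
\renewcommand{\thevthm}{\Alph{vthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\sol}{\mathcal S}
\newcommand{\Ls}{\Lambda^s}
\newcommand{\Lu}{\Lambda^u}
\newcommand{\Lo}{\Lambda^o}

\title[Basic sets with one-dimensional unstable bundle]{Basic Sets with One-Dimensional Unstable Bundle: Algebraic Models, Dendrites, and Classification in 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the structure of all hyperbolic basic sets with one-dimensional unstable bundle. If such a set is topologically mixing, then either its stable sets are totally disconnected, or it is derived from an automorphism of a toral solenoid, or its stable sets are noncompact dendrites. For attractors this is a theorem of Brown. As a consequence we list all basic sets in 3-manifolds. The list consists of the classical types and one further family, whose stable sets are dendrites with dense branch points. An explicit construction shows that this family occurs.
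\end{abstract}

\maketitle

\section{Introduction}

Smale's spectral decomposition breaks a hyperbolic system into \emph{basic sets}, that is, compact, transitive, locally maximal hyperbolic sets. One would like to know which spaces, and which dynamics, arise in this way. The examples in \cite{Smale} are all locally the product of a totally disconnected set and a Euclidean space. In manifolds of high dimension no description of this kind holds \cite{Jones}. Much more can be said when one of the invariant bundles is a line field. Franks and Newhouse \cite{Franks,Newhouse} showed that Anosov diffeomorphisms with this property are conjugate to toral automorphisms, and Brown extended their theorem to attractors.

\begin{vthm}[Brown \cite{Brown}]\label{thm:Brown}
A topologically mixing hyperbolic attractor with $\dim E^u=1$ is either expanding or conjugate to an automorphism of a toral solenoid.
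\end{vthm}

Together with the work of Williams \cite{Williams} and Plykin \cite{Plykin}, this gives a list of the attractors, and of the 2-dimensional basic sets, in 3-manifolds. It answers a question of Bonatti \cite{Bonatti}. It leaves untreated the 1-dimensional basic sets of saddle type, which are neither attractors nor repellers.

In this article we remove the assumption that the basic set is an attractor. For $x$ in a basic set $\Lambda$, call
\[\Ls(x)=W^s(x)\cap\Lambda,\qquad \Lu(x)=W^u(x)\cap\Lambda\]
the \emph{stable} and \emph{unstable sets} of $x$. When $\dim E^u=1$, an unstable set is a closed subset of a line, and its bounded complementary intervals are called \emph{gaps}.

We say that $\Lambda$ is \emph{derived from} a toral solenoid (see Section \ref{sec:sol}) if $\Lambda$, or its orientation double cover, has a semiconjugacy $\pi$ onto the shift automorphism with the following properties. The map $\pi$ identifies the two ends of each gap. It identifies in pairs the finitely many points at which an unstable set terminates. It makes no other identification, and it maps each stable set homeomorphically onto a stable set. Smale's DA repeller is related to its linear model in this way.

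A \emph{noncompact dendrite} is a noncompact, locally compact, connected, locally connected metrizable space containing no simple closed curve.

\begin{theorem}\label{thm:main}
Let $\Lambda\subset U\subset M$ be an infinite, topologically mixing basic set for a $C^1$ embedding $f\colon U\to M$, with $\dim E^u=1$. Then one of the following holds.
\begin{enumerate}
\item The stable sets are totally disconnected. In this case $\Lambda$ is an expanding attractor or is conjugate to a subshift of finite type.
\item $\Lambda$ is derived from a toral solenoid $\sol_A$, where $A$ is a hyperbolic $d\times d$ matrix, $d\ge2$, with a single expanding eigenvalue. In this case the stable sets are locally the product of $\R^{d-1}$ with a point or a Cantor set.
\item Every stable set is a noncompact dendrite. In this case either the stable sets are lines and $\Lambda$ is derived from a generalized pseudo-Anosov homeomorphism of a closed surface, or the branch points are dense, have finite order, and fill finitely many periodic unstable sets.
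\end{enumerate}
\end{theorem}

There is no restriction on $\dim M$. The last two alternatives overlap only for sets derived from $\T^2$. The proof does not use Theorem \ref{thm:Brown}, and it gives a short new proof of that result. A single loop in a stable set now forces an algebraic model.

\begin{corollary}\label{cor:loop}
Let $\Lambda$ be as in Theorem \ref{thm:main}. If some stable set contains a simple closed curve, then $\Lambda$ is derived from a toral solenoid and the components of its stable sets are copies of $\R^k$ with $k\ge2$. In particular, no open subset of a stable set is homeomorphic to an open subset of the Sierpi\'nski carpet or of the Menger curve.
\end{corollary}

In a 3-manifold, every infinite basic set has an invariant bundle of dimension one. We thus obtain a complete list.

\begin{theorem}\label{thm:3D}
Let $\Lambda$ be an infinite, topologically mixing basic set in a 3-manifold. Replacing $f$ by $f^{-1}$ if necessary, assume $\dim E^u=1$.
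\begin{description}
\item[$\dim\Lambda=0$] $\Lambda$ is conjugate to a subshift of finite type.
\item[$\dim\Lambda=1$] Exactly one of the following holds:
\begin{enumerate}
\item[(a)] $\Lambda$ is an expanding attractor, hence a generalized solenoid of Williams;
\item[(b)] the stable sets are lines, and $\Lambda$ is derived from a generalized pseudo-Anosov homeomorphism;
\item[(c)] the stable sets are noncompact dendrites with dense branch points.
\end{enumerate}
\item[$\dim\Lambda=2$] $\Lambda$ is conjugate to a hyperbolic automorphism of $\T^2$, or is a codimension-one contracting repeller derived from $\T^3$.
\item[$\dim\Lambda=3$] $\Lambda$ is conjugate to a hyperbolic automorphism of $\T^3$.
\end{description}
\end{theorem}

All these types are classical except (c). For attractors, the classical examples are the only ones. For basic sets they are not.

\begin{theorem}\label{thm:example}
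There is a $C^\infty$ diffeomorphism of a closed 3-manifold with a topologically mixing basic set of type {\rm(c)}. This set is not locally the product of a totally disconnected set and a manifold.
\end{theorem}

We do not give conjugacy invariants within family (c), and we do not claim that the diffeomorphism in Theorem \ref{thm:example} is hyperbolic away from this basic set.

As in \cite{Brown}, lengths in the unstable direction are measured with the Ruelle--Sullivan measure. A saddle set has no basin, and the holonomy along its unstable sets breaks down at finitely many periodic points. For surfaces these points, and the collapsing of gaps, are well understood \cite{NP,BL}. Our main observation is that a simple closed curve can be carried past all of them. We then show that continua which can be carried arbitrarily far make the unstable flow almost periodic.

Theorem \ref{thm:main} was suggested by Rips's division of minimal systems of interval isometries into toral, surface and thin types \cite{BF,GLP}, although the proof does not use that theory. The combinatorics in Theorem \ref{thm:example} come from the thin Tribonacci system of Arnoux and Yoccoz \cite{AY,DHS}. Related self-similar trees and 2-complexes are known in the theory of free group automorphisms \cite{Coulbois,HM}.

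\section{Hyperbolic dynamics}\label{sec:hyp}

We recall standard facts; see \cite{Bowen,KH}. Throughout, $\Lambda$ is as in Theorem \ref{thm:main}.

\subsection{Local product structure and holonomy}
Fix an adapted metric with contraction rate $\kappa<1$, and a small $\epsilon>0$. For $\eta\le\epsilon$, let $\Ls_\eta(x)$ and $\Lu_\eta(x)$ be the intersections of $\Lambda$ with the open $\eta$-balls about $x$ in its stable and unstable manifolds. We give $\Ls(x)=\bigcup_n f^{-n}\Ls_\epsilon(f^nx)$ the inductive limit topology, and similarly for $\Lu(x)$. Topological statements about these sets always refer to this topology. A \emph{stable continuum} is a compact connected subset of a stable set. Its diameter is measured in $M$.

Each point of $\Lambda$ has a neighborhood, called a \emph{box}, that is the product of a local stable set and a local unstable set. Conjugating by a power of $f$, we get for each $y\in\Lu(x)$ the \emph{unstable holonomy} $h_{x,y}$. It is a homeomorphism from a neighborhood of $x$ in $\Ls(x)$ onto a neighborhood of $y$ in $\Ls(y)$, with $h_{x,y}(z)\in\Lu(z)$. The \emph{stable holonomy} between unstable sets is defined in the same way. It is monotone, because local stable manifolds are disjoint discs of codimension one.

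Since $f$ is mixing and $\Lambda$ is infinite, unstable sets are dense and have no isolated points. For each $\rho>0$, every unstable set has a compact segment that meets $\Ls_\rho(y)$ for all $y\in\Lambda$. If $\Lambda$ is not an attractor, the unstable sets are totally disconnected.

\subsection{Orientation}
If $E^u$ has a continuous orientation that $Df$ preserves everywhere or reverses everywhere, set $\Lo=\Lambda$. Otherwise let $\Lo$ be the double cover of $\Lambda$ by the orientations of $E^u$. It is a locally maximal hyperbolic set in a double cover of a neighborhood of $\Lambda$.

In the second case $\Lo$ is again mixing. Indeed, periodic points are dense in $\Lo$, and each mixing component projects onto $\Lambda$. Two such components would give an orientation of the first kind. Stable sets of $\Lo$ project homeomorphically to stable sets of $\Lambda$.

\subsection{The unstable measure}
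Let $\lambda=e^h>1$, where $h$ is the entropy of $f|_\Lambda$. Then $\lambda$ is the spectral radius of the matrix of a Markov partition, so it is an algebraic integer.

\begin{theorem}[Ruelle, Sullivan \cite{RS}]
The unstable sets carry non-atomic Radon measures $\mu$ of full support that are invariant under stable holonomy and satisfy $\mu(fE)=\lambda\mu(E)$.
\end{theorem}

By compactness, $\mu(\Lu_\epsilon(x))$ is bounded away from $0$ and $\infty$. Hence $\mu(\Lu_\eta(x))\to0$ uniformly as $\eta\to0$, and every noncompact ray in an unstable set has infinite measure.

\subsection{Continua}
We use the following facts; see \cite{Nadler}. In a locally compact metrizable space, a compact component has a basis of compact open neighborhoods. If the component of $x$ is not compact, then the component of $x$ in any compact neighborhood $N$ reaches the boundary of $N$. Finally, for each $\eta>0$, a compact dendrite contains a finite tree whose complementary components all have diameter less than $\eta$.

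\section{Toral solenoids}\label{sec:sol}

A nonsingular integer $d\times d$ matrix $A$ defines the \emph{toral solenoid} $\sol_A=\varprojlim(\T^d,A)$, a compact abelian group with a shift automorphism $\sigma_A$. The kernel $\Sigma$ of the projection to the zeroth coordinate is a point if $|\det A|=1$ and a Cantor set otherwise. It is contracted by $\sigma_A$.

There is a homomorphism $\exp\colon\R^d\to\sol_A$ with $\sigma_A\exp v=\exp Av$. Near $0$ the solenoid is the product of $\Sigma$ and a ball in $\R^d$. If $A$ is hyperbolic with stable space $E^s_A$, the stable sets of $\sigma_A$ are locally $\Sigma\times E^s_A$, and their components are copies of $E_A^s$.

The following criterion is a variant of Lawton's description of expansive group automorphisms \cite{Lawton}.

\begin{lemma}\label{lem:solenoid}
Let $\varphi_s$ be a minimal equicontinuous flow on a compact metric space $X$. Let $f$ be a homeomorphism of $X$ with $f\varphi_s=\varphi_{\nu s}f$, where $\nu$ is a real algebraic integer and $|\nu|>1$. Suppose some fixed point of an iterate $f^m$ has a neighborhood containing no other full $f^m$-orbit. Then $f$ is conjugate to some $\sigma_A$. Under the conjugacy, $\varphi_s$ is translation by $\exp(sv_u)$, where $Av_u=\nu v_u$.
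\end{lemma}

\begin{proof}
The uniform closure of $\{\varphi_s\}$ is a compact connected abelian group acting simply transitively on $X$. Identify $X$ with it, so that $\varphi_s$ is translation along a dense one-parameter subgroup $\iota$. Then $f(x)=f(0)+Bx$ for an automorphism $B$ with $B\iota(s)=\iota(\nu s)$.

Restriction to $\iota$ embeds the dual group $\widehat X$ in $\R$, and $B$ acts on it as multiplication by $\nu$. Since $\nu\neq1$, the map $B-\mathrm{id}$ is onto. So $f$ has a fixed point, which we take as the origin.

By hypothesis, some neighborhood $N$ of $0$ contains no nontrivial $B$-invariant subgroup. Choose finitely many characters whose common kernel lies in $N$, and let $L$ be the $\Z[\nu]$-module they generate. It is a free abelian group of finite rank $d$. The annihilator of $\bigcup_n\nu^{-n}L$ is an invariant subgroup contained in $N$, so $\widehat X=\bigcup_n\nu^{-n}L$. Dualizing gives $X=\sol_A$, where $A$ is dual to multiplication by $\nu$ on $L$.
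\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

In Sections \ref{sec:prelim}--\ref{sec:case2} we replace $\Lambda$ by $\Lo$, and $f$ by an iterate that preserves the orientation of $E^u$. We replace $\lambda$ by the corresponding power. Each unstable set is then linearly ordered. For $y\in\Lu(x)$, let $\ell(x,y)$ be the measure of the segment from $x$ to $y$, taken negative if $y<x$. Stable holonomy preserves $\ell$. We have $\ell(x,y)=0$ only if $x=y$ or $x$ and $y$ are the two ends of a gap.

\subsection{Preliminaries}\label{sec:prelim}

\subsubsection{Gaps}
Let $\partial^+$ be the set of points that are isolated from the right in their unstable sets. Let $P^+\subset\partial^+$ be the set of points that are maxima of their unstable sets. Define $\partial^-$ and $P^-$ symmetrically, and put $\partial=\partial^+\cup\partial^-$ and $P=P^+\cup P^-$. The sets $\partial^+$ and $\partial^-$ are disjoint. A point $x\in\partial\setminus P$ is one end of a gap, and we write $x^*$ for the other end.

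For $\eta\le\epsilon$, let $Z_\eta$ be the set of $x$ such that $\Lu_\eta(x)$ has no point to the right of $x$.

\begin{lemma}\label{lem:gaps}\
\begin{enumerate}
\item[(a)] $P$ is a finite set of periodic points, and $\partial^\pm=\bigcup_{p\in P^\pm}\Ls(p)$. Each $Z_\eta$ is a compact subset of the union of these stable sets.
\item[(b)] The map $x\mapsto x^*$ commutes with $f$. It is a homeomorphism from $\partial^+\setminus P$ onto $\partial^-\setminus P$ in the topology of the stable sets.
\item[(c)] Let $p,q\in P$. If $z_k\to p$ in $\Ls(p)$, with $z_k\ne p$ and $z_k^*\in\Ls(q)$, then $z_k^*\to q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $Z_\eta$ is closed, $f(Z_\eta)\subset Z_\eta$, and $\partial^+=\bigcup_nf^{-n}Z_\epsilon$. Cover $\Lambda$ by finitely many boxes much smaller than $\eta$. In each box, $Z_\eta$ lies in the rightmost local stable set. So $Z_\eta$ is a compact subset of finitely many stable sets. For $\eta=\epsilon$ these are permuted by $f$. Since stable holonomy preserves $\partial^+$, their union is $\partial^+$. Finally $P^+=\bigcap_{n\ge0}f^n(Z_\epsilon)$, which consists of the periodic points of these stable sets. The same holds on the left, which proves (a).

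Near $x$, the map $z\mapsto z^*$ is $h_{x,x^*}$. This proves (b).

For (c), pass to an iterate fixing $P$ pointwise. Choose a compact $K\subset\Ls(p)\setminus\{p\}$ whose iterates cover $\Ls(p)\setminus\{p\}$. Then $z_k\in f^{n_k}K$ with $n_k\to\infty$. Hence $z_k^*$ lies in the image under $f^{n_k}$ of the compact set $K^*\cap\Ls(q)$.
\end{proof}

From now on we assume that $f$ fixes each point of $P$. No unstable set contains two periodic points, so no unstable set has both a maximum and a minimum.

For $t\ge0$, let $x+t$ be the smallest $y\ge x$ with $\ell(x,y)=t$. It is defined unless $\ell(x,p)<t$ for some $p\in P^+\cap\Lu(x)$. Define $x-t$ symmetrically. Let
\[R_t=\bigcup_{p\in P}\{z\in\Lu(p):|\ell(z,p)|\le t\}.\]
This is a finite union of compact unstable segments. So it meets every compact subset of a stable set in finitely many points. Off $R_t$, both $x+t$ and $x-t$ are defined.

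\begin{lemma}\label{lem:plus}
On each stable set, the map $x\mapsto x+t$ is injective and has open domain. Near each point $x$ of its domain it agrees with $h_{x,x+t}$.
\end{lemma}

\begin{proof}
Let $t>0$ and $h=h_{x,x+t}$. Then $x+t\notin\partial^-$. For $z$ near $x$ we therefore have $\ell(z,hz)=t$ and $hz\notin\partial^-$, so $hz=z+t$. If $z+t=z'+t$ and $z\ne z'$, then $z$ and $z'$ are the ends of a gap. They then lie in different stable sets.
\end{proof}

\subsubsection{Parallel points}

\begin{definition}
Two points $x,x'$ of a stable set are \emph{$L$-parallel} if, for every $w\in\Lu(x)$ with $|\ell(x,w)|\le L$, there is $w'\in\Lu(x')\cap\Ls(w)$ with $\ell(x',w')=\ell(x,w)$.
\end{definition}

If $x,x'$ are $L$-parallel, then $f^{-n}x,f^{-n}x'$ are $\lambda^{-n}L$-parallel.

\begin{lemma}\label{lem:parallel}\
\begin{enumerate}
\item[(a)] Any two points of a stable continuum disjoint from $R_L$ are $L$-parallel.
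\item[(b)] Let $J$ be a simple closed curve in a stable set. Any two points of $J$ outside the countable set $J\cap\bigcup_tR_t$ are $L$-parallel for every $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry we consider only $w\ge x$. Such a point is $x+t$ or $(x+t)^*$, where $t=\ell(x,w)$.

(a) Let $C$ be the continuum and $t\le L$. By Lemma \ref{lem:plus}, $C+t$ is a stable continuum, and it is disjoint from $P$. If it lies in $\partial^+$, then $(C+t)^*$ is also a stable continuum. So we may take $w'=x'+t$ or $w'=(x'+t)^*$.

(b) We first carry a simple closed curve $J\subset\Ls(p)$, with $p\in P^+$, across the gap. If $p\notin J$, then $J^*$ is a simple closed curve. If $p\in J$, then $J\setminus\{p\}$ is \emph{connected}, so $(J\setminus\{p\})^*$ lies in a single stable set $\Ls(q)$ with $q\in P^-$. By Lemma \ref{lem:gaps}(c), adding $q$ to it gives a simple closed curve. In both cases we call the resulting curve $J^*$.

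It now suffices to show that $x+t$ and $x'+t$ lie on a simple closed curve in a stable set. We argue by induction on the finite number $m$ of points $z\in J$ at which $z+t$ is undefined. If $m=0$, take the curve $J+t$.

Otherwise let $t_1<t$ be the least value of $\ell(z,p)$ over $z\in J$ and $p\in P^+\cap\Lu(z)$. Then $J+t_1$ is a simple closed curve through a point $p\in P^+$. Consider the curve $(J+t_1)^*$, in which $p$ has been replaced by some $q\in P^-$. Since $\Lu(q)$ has no maximum, translation by $t-t_1$ is undefined at fewer than $m$ points of this curve. We have $x+t=(x+t_1)^*+(t-t_1)$, and likewise for $x'$. This completes the induction.
\end{proof}

\begin{definition}
We say that $\Lambda$ has \emph{close parallels} if there are $k$-parallel points $x_k,x_k'$, for $k=1,2,\dots$, such that $d(x_k,x_k')\to0$ and $x_k'\notin\Ls_\epsilon(x_k)$.
\end{definition}

\begin{lemma}\label{lem:close}
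Suppose that $\Lambda$ does not have close parallels. Then
\begin{enumerate}
\item[(a)] no stable set contains a simple closed curve;
\item[(b)] for each $\eta>0$ there is an $L$ such that every stable continuum of diameter at least $\eta$ meets $R_L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose either statement fails. By Lemma \ref{lem:parallel}, there is $\eta>0$ with the following property. For each $L$, some stable continuum of diameter at least $\eta$ has a dense subset of pairwise $L$-parallel points.

Given $k$, choose $m$ so that among any $m$ points of $\Lambda$, two are within $1/k$. Choose $n$ with $\kappa^n\epsilon<\eta/2m$, and take $L=\lambda^nk$. The dense subset contains $m$ points at mutual distances at least $\eta/2m$. Their images under $f^{-n}$ are pairwise $k$-parallel, and none lies in the set $\Ls_\epsilon$ of another. Two of them are within $1/k$. So $\Lambda$ has close parallels, a contradiction.
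\end{proof}

\subsection{Case 1: $\Lambda$ has close parallels}\label{sec:case1}

\begin{proposition}\label{prop:toral}
If $\Lambda$ has close parallels, then it is derived from a toral solenoid $\sol_A$, where $A$ is hyperbolic with a single expanding eigenvalue.
\end{proposition}

\subsubsection{Periods}
Call $t\ne0$ a \emph{$\rho$-period} if for every $y\in\Lambda$ there are $z\in\Ls_\rho(y)$ and $z'\in\Lu(z)\cap\Ls(z)$ with $\ell(z,z')=t$.

\begin{lemma}\label{lem:periods}
For every $\rho>0$ there are arbitrarily small $\rho$-periods.
\end{lemma}

\begin{proof}
We may assume that $x_k$ and $x_k'$ converge to a point $x$. Let $x_k''$ be the point of $\Ls_\epsilon(x_k)\cap\Lu_\epsilon(x_k')$, and put $t_k=\ell(x_k'',x_k')$. Then $t_k\to0$. The points $x_k''$ and $x_k'$ are distinct and lie in one stable set, so they are not the ends of a gap. Thus $t_k\neq0$.

Fix a compact segment $I\subset\Lu(x)$ that contains $x$ and meets every set $\Ls_{\rho/2}(y)$. For large $k$, stable holonomy carries $I$ to segments $I_k\subset\Lu(x_k)$ and $I_k''\subset\Lu(x_k'')$, moving points by an amount tending to $0$. So $I_k''$ meets every $\Ls_\rho(y)$.

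Let $z\in I''_k$ and let $w$ be the corresponding point of $I_k$. Then $w\in\Ls(z)$ and $\ell(x_k,w)=\ell(x_k'',z)$, and this number is bounded independently of $k$. Since $x_k,x_k'$ are $k$-parallel, for large $k$ there is $z'\in\Lu(x_k')\cap\Ls(w)$ with $\ell(x_k',z')=\ell(x_k,w)$. Then $z'\in\Lu(z)\cap\Ls(z)$ and $\ell(z,z')=t_k$.
\end{proof}

Fix $\rho$ so small that stable holonomy from $y$ to any $z\in\Ls_\rho(y)$ is defined on $\Lu_\rho(y)$. Let $t$ be a $\rho$-period. If $y'\in\Lu_\rho(y)$ and $\ell(y,y')=t$, the holonomy takes $y'$ to $z'$ or to $(z')^*$. This gives the following statement, which is symmetric in $y$ and $y'$:
\begin{equation}\label{eq:period}
\parbox{0.85\textwidth}{if $y'\in\Lu_\rho(y)$ and $|\ell(y,y')|=|t|$, then either $y'\in\Ls(y)$, or one of the two points lies in $\partial^+$ and the other in $\partial^-$.}
\end{equation}

\begin{lemma}\label{lem:match}
For each $p\in P^+$ there is $p^*\in P^-$ such that $x\mapsto x^*$ extends to a homeomorphism $\Ls(p)\to\Ls(p^*)$ taking $p$ to $p^*$.
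\end{lemma}

\begin{proof}
Let $y_1,y_2\in\Ls(p)\setminus\{p\}$. We show that $y_1^*$ and $y_2^*$ lie in one stable set. After applying a negative power of $f$, we may assume $y_i^*\in\Lu_{\rho/2}(y_i)$.

Let $t$ be a very small $\rho$-period. There is $w_1<y_1$, close to $y_1$, with $\ell(w_1,y_1)=|t|$. By \eqref{eq:period} it is an end of a gap. We take it to be the left end, so that $w_1<w_1^*<y_1$. The stable holonomy from $y_1$ to $y_2$ carries this gap to a gap $w_2<w_2^*$ close to $y_2$. Hence $w_1^*$ and $w_2^*$ lie in one stable set.

The points $w_i^*$ and $y_i^*$ both lie in $\partial^-$, and $\ell(w_i^*,y_i^*)=|t|$. So \eqref{eq:period} gives $y_i^*\in\Ls(w_i^*)$, and therefore $y_1^*\in\Ls(y_2^*)$.

The same argument applies to $P^-$. The lemma now follows from Lemma \ref{lem:gaps}(b) and (c).
\end{proof}

\subsubsection{The unstable flow}
Let $X$ be the quotient of $\Lambda$ by the identifications $x\sim x^*$ for $x\in\partial^+$, including $p\sim p^*$. Let $\pi\colon\Lambda\to X$ be the projection.

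The relation is closed. Indeed, suppose $x_k\in\partial^+$, $x_k\to x$ and $x_k^*\to y$. If no $Z_\eta$ contains a subsequence, then $x=y$. Otherwise a subsequence converges within a stable set, and $y=x^*$. So $X$ is compact and metrizable.

The map $\pi$ is injective on each stable set, and the images of two stable sets are equal or disjoint. We call these images the stable sets of $X$. We call the images of local stable sets \emph{plaques}.

Join $\Lu(p)$ to $\Lu(p^*)$ for each $p\in P^+$. The images in $X$ of the unstable sets then become lines, parametrized by $\ell$. Translation along these lines is a flow $\varphi_s$ on $X$ with $f\varphi_s=\varphi_{\lambda s}f$.

If $x\notin\partial$, a box about $x$ projects to the product of a plaque and an interval. If $x\in\partial^+$, boxes about $x$ and $x^*$ project to the two halves of such a product, glued by Lemma \ref{lem:match}. In these \emph{flow boxes}, $\varphi_s$ is translation in the interval. So the flow is continuous and locally maps plaques to plaques. It is minimal, since unstable sets are dense.

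\begin{lemma}\label{lem:equi}
The flow $\varphi_s$ is equicontinuous.
\end{lemma}

\begin{proof}
Using a finite cover by flow boxes, choose $\rho,\tau>0$ such that $\varphi_s(\pi\Ls_\rho(y))$ lies in a single stable set whenever $y\in\Lambda$ and $|s|\le\tau$. Let $t$ be a $\rho$-period with $|t|\le\tau$. For $y\in\Lambda$, take $z$ and $z'$ as in the definition of a period. Then
\[\varphi_t\pi y,\qquad \varphi_t\pi z=\pi z',\qquad \pi z,\qquad\pi y\]
all lie in one stable set. So $\varphi_t$ preserves every stable set of $X$. It lifts to a bijection $\psi$ of $\Lambda$ with $\psi(y)\in\Ls(y)$ for all $y$.

The map $\psi$ is continuous along stable sets. Along $\Lu(y)$, near $y$, it is the stable holonomy from $y$ to $\psi(y)$, because that holonomy preserves $\ell$. Hence the sets
\[O_n=\{y:f^n\psi(y)\in\Ls_\epsilon(f^ny)\}\]
are open. They increase and cover $\Lambda$, so $O_N=\Lambda$ for some $N$. Thus for $n\ge N$ the lift $f^n\psi f^{-n}$ of $\varphi_{\lambda^nt}$, and its inverse, move every point by at most $\kappa^{n-N}\epsilon$.

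Fix $m\ge N$. By the greedy algorithm, every real number $s$ is a finite sum
\[s=r+\sum_{n\ge m}d_n\lambda^nt,\qquad |r|\le\lambda^m|t|,\quad d_n\in\Z,\quad|d_n|\le\lambda .\]
Then $\varphi_{s-r}$ has a lift that moves every point by at most $\lambda\epsilon\kappa^{m-N}/(1-\kappa)$. Since $\pi$ is uniformly continuous, the uniform distance from $\varphi_s$ to $\varphi_r$ is bounded by a quantity that is independent of $s$ and tends to $0$ as $m\to\infty$. For each $m$, the maps $\varphi_r$ with $|r|\le\lambda^m|t|$ form an equicontinuous family. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:toral}]
Return to the original map $f$ on $\Lo$, and to the original $\lambda$. This map descends to $X$ and satisfies $f\varphi_s=\varphi_{\nu s}f$ with $\nu=\pm\lambda$. There is a periodic point $x_0\notin\partial$. Its fiber under $\pi$ is a single point, so by expansiveness $\pi x_0$ satisfies the last hypothesis of Lemma \ref{lem:solenoid}. Hence $(X,f)$ is conjugate to some $(\sol_A,\sigma_A)$.

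Let $v\in\R^d$ be small. In a flow box at $0$ there is a small $s$ such that $\exp(v-sv_u)$ lies in the plaque of $0$. Its forward orbit stays near $0$ and converges to $0$, so $A^n(v-sv_u)\to0$. Thus $\R^d$ is the sum of $\R v_u$ and the contracting subspace of $A$.

Each plaque lies in a local stable set of $\sigma_A$. Plaques are local cross-sections of $\varphi_s$, and a local stable set of $\sigma_A$ meets a short flow line at most once. So plaques are open in the stable sets of $\sigma_A$. Therefore $\pi$ maps stable sets homeomorphically onto stable sets.
\end{proof}

\subsection{Case 2: $\Lambda$ does not have close parallels}\label{sec:case2}

\begin{proposition}\label{prop:dendrite}
Suppose that $\Lambda$ contains a nontrivial stable continuum and does not have close parallels. Then every stable set is a noncompact dendrite.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:close}(a) there are no simple closed curves. We prove the other properties in four steps.

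\emph{No nontrivial component of a stable set is compact.} Suppose $C$ is such a component. By Lemma \ref{lem:close}(b) it meets the unstable set of a point of $P$, say of $P^+$. Let $t$ be the least value of $\ell(z,p)$ over $z\in C$ and $p\in P^+\cap\Lu(z)$. Translation by $t$ is defined on $C$, and hence on a compact open neighborhood $D$ of $C$.

The continuum $C+t$ is nontrivial and contains a point $p\in P^+$. By Lemma \ref{lem:plus}, $(D+t)\cap\Ls(p)$ is compact and open in $\Ls(p)$. So the component of $p$ in $\Ls(p)$ is compact and nontrivial. But $f$ maps this component onto itself, and the iterates of $f$ contract compact subsets of $\Ls(p)$ to $p$. This is a contradiction.

\emph{No component is a point.} Let $E$ be the set of points that lie in a nontrivial stable continuum. It is nonempty. Unstable holonomies are local homeomorphisms, so $E$ is a union of unstable sets and is therefore dense. By the first step, each $x\in E$ lies in a continuum in the closure of $\Ls_{\epsilon/2}(x)$ that reaches the boundary of $W^s_{\epsilon/2}(x)$. Taking Hausdorff limits shows that $E$ is closed. Thus $E=\Lambda$, and all components are noncompact.

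\emph{Stable sets are locally connected.} If not, some point $y$ has a compact neighborhood $N$ in $\Ls(y)$ such that the component of $y$ in $N$ is not a neighborhood of $y$. Then there are points $y_k\to y$ lying in pairwise distinct components of $N$. Each of these components reaches the boundary of $N$. So we have infinitely many disjoint continua in $N$ with diameters bounded below. For each $L$ the set $R_L\cap N$ is finite, so one of these continua misses $R_L$. This contradicts Lemma \ref{lem:close}(b).

\emph{Stable sets are connected.} We can now cover $\Lambda$ by finitely many boxes with connected stable factors. So there is $\eta>0$ such that each $\Ls_\eta(x)$ lies in a single component of $\Ls(x)$. If $y\in\Ls(x)$, then $f^ny\in\Ls_\eta(f^nx)$ for large $n$. Hence $x$ and $y$ lie in the same component.
\end{proof}

\subsection{Branch points}
The \emph{order} of a point $x$ in a dendrite is the number of components of the complement of $x$. It depends only on a neighborhood of $x$. Points of order one are \emph{endpoints}, and points of order at least three are \emph{branch points}.

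By a \emph{generalized pseudo-Anosov homeomorphism} we mean a pseudo-Anosov homeomorphism that is allowed to have one-pronged singularities, or no singularities at all. A basic set is \emph{derived from} it if it is the quotient obtained by collapsing the gaps, the points of $P$ being identified in finite groups.

\begin{proposition}\label{prop:branch}
Suppose the stable sets of $\Lambda$ are noncompact dendrites.
\begin{enumerate}
\item[(a)] If there are branch points, then they are dense in every stable set, have finite order, and fill finitely many periodic unstable sets.
\item[(b)] Otherwise the stable sets are lines, and $\Lambda$ is derived from a generalized pseudo-Anosov homeomorphism of a closed surface.
\end{enumerate}
\end{proposition}

\begin{proof}
Order is preserved by unstable holonomy. So the points of a given order form a union of unstable sets. If there are any such points, they are dense in $\Lambda$ and, by local product structure, in each stable set.

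(a) Fix a small $\eta>0$. Call $x$ \emph{large} if three arcs issuing from $x$, and otherwise disjoint, leave $\Ls_\eta(x)$. By approximation with finite trees, a compact dendrite contains only finitely many points with three branches of a given size. Using a finite cover by boxes, we see that the large points lie in finitely many unstable sets.

If $x$ is any branch point, then $f^{-n}x$ is large for all large $n$. So there are only finitely many unstable sets of branch points. They are permuted by $f$, and each therefore contains a periodic point $p$. If $p$ had infinite order, applying negative powers of $f$ would give arbitrarily many branches at $p$ leaving $\Ls_\eta(p)$. This contradicts local connectedness.

(b) Each stable set is an interval. Its endpoints are not dense in it, so there are none, and it is a line. The set $P$ and the map $x\mapsto x^*$ make sense without an orientation. For $p\in P$, the set $\Ls(p)\setminus\{p\}$ consists of two rays. By Lemma \ref{lem:gaps}, the map $x\mapsto x^*$ pairs off these finitely many rays.

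Identify the ends of each gap, and identify the initial points of paired rays. The points of $P$ are then grouped into cycles. Away from $P$ the quotient is covered by flow boxes, which are now rectangles. At a cycle of length $k$ it consists of $k$ half-rectangles glued cyclically, and this is a disc with a $k$-pronged singularity. So the quotient is a closed surface with two transverse invariant singular foliations. The Ruelle--Sullivan measures for $f$ and $f^{-1}$ are transverse measures for them, scaled by $\lambda^{\pm1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose there is no nontrivial stable continuum. Then the stable sets are totally disconnected. If $\Lambda$ is an attractor, it is expanding. If not, it is zero-dimensional, and hence conjugate to a subshift of finite type \cite{Bowen}.

Suppose there is a nontrivial stable continuum. If $\Lo$ has close parallels, Proposition \ref{prop:toral} gives (2), with $d\ge2$ because the stable sets contain a continuum. If it does not, Propositions \ref{prop:dendrite} and \ref{prop:branch} give (3).
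\end{proof}

We note how Theorem \ref{thm:Brown} is recovered. If $\Lambda$ is a nonexpanding attractor, then $\partial$ and all the sets $R_L$ are empty. By Lemma \ref{lem:close}(b) we are in Case 1, and $\pi$ is a conjugacy. If $\Lo\ne\Lambda$, the deck transformation would reverse $\varphi_s$, and so would have the form $x\mapsto c-x$. Such a map has a fixed point, because $\sol_A$ is divisible. So $\Lo=\Lambda$.

\section{Proof of Corollary \ref{cor:loop} and Theorem \ref{thm:3D}}

\begin{proof}[Proof of Corollary \ref{cor:loop}]
A simple closed curve excludes alternatives (1) and (3) of Theorem \ref{thm:main}, and it excludes $d=2$ in alternative (2). Every nonempty open subset of the carpet or of the Menger curve is 1-dimensional and contains a simple closed curve.
\end{proof}

For attractors, the next lemma follows from \cite{JWZ}, as in \cite{Brown}.

\begin{lemma}\label{lem:det}
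If $\dim M=3$ and alternative {\rm(2)} holds, then $d\le3$ and $|\det A|=1$.
\end{lemma}

\begin{proof}
The stable sets are locally $\Sigma\times\R^{d-1}$ and lie in surfaces. So $d\le3$, and $\Sigma$ is a point if $d=3$. Suppose that $d=2$ and $\Sigma$ is infinite.

Translation by $\Sigma$ preserves the stable sets of $\sol_A$, so it lifts to an action on $\Lo$. Fix a small open subgroup $H\subset\Sigma$. For $y\in\Lo$, the stable lines through the points $hy$, $h\in H$, form near $y$ a family of disjoint parallel arcs in the disc $W^s_\epsilon(y)$. These arcs are linearly ordered, up to reversal. Let $E(y)\subset H$ be the pair of indices of the two extreme arcs. By definition, $E(hy)=E(y)-h$.

The pair $E(y)$ does not change as $y$ moves along its stable line. Nor does it change as $y$ moves in a local unstable set, since the local unstable manifolds carry the arcs by an isotopy to the nearby stable disc.

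The stable direction of $A$ is irrational, so stable lines are dense in $\sol_A$. Take $y\notin\partial$. Its stable line meets the local unstable set of $hy$ for a dense set of $h\in H$. For all these $h$ we get $E(y)-h=E(y)$. This is impossible, because $H$ is infinite and $E(y)$ has two elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3D}]
Apply Theorem \ref{thm:main}. In alternative (1), $\Lambda$ is a subshift of finite type or a 1-dimensional expanding attractor. The latter is a generalized solenoid by \cite{Williams}.

In alternative (2), the solenoid is $\T^2$ or $\T^3$, by Lemma \ref{lem:det}. If $\Lambda$ is an attractor, it is conjugate to the toral automorphism. Suppose it is not. If $d=2$, the stable sets are lines, and Proposition \ref{prop:branch}(b) gives type (b). If $d=3$, the stable sets are open in the stable manifolds, so $\Lambda$ is a 2-dimensional contracting repeller.

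In alternative (3) we may assume that $\Lambda$ is not an attractor, since nonexpanding attractors fall under (2). Then $\Lambda$ is locally the product of a Cantor set and a dendrite. It is 1-dimensional, of type (b) or (c).
\end{proof}

\section{Proof of Theorem \ref{thm:example}}

We build an isolating block from three hexagonal prisms and five bands. The map will contract the block horizontally and double heights.

\subsection{The block}
Let $V$ be a small regular hexagon. Label the middle thirds of its sides $a_1,a_2,a_3,b_1,b_2,b_3$ in cyclic order, and call them \emph{ports}. Let $S_1,S_2,S_3$ be Euclidean rectangles of lengths $4,5,6$. Glue the two ends of $S_i$ to $a_i$ and $b_i$ so as to form a flat oriented surface $\Omega$.

Form an $\R$-bundle over $\Omega$ from $V\times\R$, with height $y$, and the $S_i\times\R$, with height $u$. We glue by $y=u$ over $a_i$ and by $y=u+c_i$ over $b_i$, where
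\[c_1=\tfrac7{15},\qquad c_2=\tfrac{11}{15},\qquad c_3=\tfrac{13}{15}.\]
Let $M$ be a slight enlargement of this bundle to an open 3-manifold. Fix a smooth $\chi\colon S_1\to[0,1]$ that equals $0$ near $a_1$ and $1$ near $b_1$.

The block $B_0$ is the union of the eight pieces in the following table. The last two columns describe the map $f$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|l|l}
\text{piece}&\text{horizontal image}&\text{new height}\\\hline
V_L=V\times[0,\frac37]&\text{hexagon }H_L\subset V&2y\\
V_M=V\times[\frac7{15},\frac8{15}]&\text{hexagon }H_M\subset S_3&2y-\frac{14}{15}\\
V_R=V\times[\frac47,1]&\text{hexagon }H_R\subset V&2y-1\\
T_2=S_2\times[0,\frac4{15}]&H_L\text{ to }H_R,\text{ through }S_1&2u\\
T_3=S_3\times[0,\frac2{15}]&H_L\text{ to }H_R,\text{ through }S_2&2u\\
T_-=S_1\times[0,\frac1{15}]&H_L\text{ to }H_M,\text{ through }a_3&2u\\
T_+=S_1\times[\frac7{15},\frac8{15}]&H_M\text{ to }H_R,\text{ through }b_3&2u-\frac{14}{15}\\
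T_0=\{\frac17\le2u-\frac{\chi}{15}\le\frac67\}\subset S_1\times\R&H_L\text{ to }H_R,\text{ inside }V&2u-\frac\chi{15}
\end{array}
\]
When an image meets some $S_j$, the new height is given in the coordinate of $S_j\times\R$, and is continued into $V\times\R$ by the gluing.

The bands $T_2,T_3,T_0$ join $V_L$ to $V_R$. The band $T_-$ joins $V_L$ to $V_M$, and $T_+$ joins $V_M$ to $V_R$. The height formulas agree at all ten band ends. For instance, at the $b_1$ end of $T_0$ and of $T_+$, the new height in $V\times\R$ is $2u-\frac1{15}=2(u+c_1)-1$. The vertical data are symmetric under $y\mapsto1-y$, which exchanges $a_i$ with $b_i$.

\subsection{The horizontal maps}
The hexagons $H_L,H_M,H_R$ are images of $V$ under orientation-preserving similarities of small ratio $\delta$. Place $H_L$ near the corner of $V$ between $a_1$ and $a_2$. Place $H_R$ near the corner between $b_1$ and $b_2$. Place $H_M$ at the center of $S_3$, with its port $b_1$ facing the end $a_3$.

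Join the ports $a_2,a_3$ of $H_L$ to the ports $a_1,a_2$ of $V$. Join the ports $b_2,b_3$ of $H_R$ to the ports $b_1,b_2$ of $V$. These four arcs can be taken disjoint, because cyclic order is respected. Continued through $S_1$ and $S_2$, they give the cores of the images of $T_2$ and $T_3$.

The port $a_1$ of $H_L$ and the port $b_1$ of $H_R$ now face the same region of $V$. This region also contains $a_3$ and $b_3$, on opposite sides. In it we draw the cores of the images of $T_-$, $T_+$ and $T_0$. They are disjoint, except that the core for $T_0$ begins along the core for $T_-$ and ends along the core for $T_+$.

Since $V$ is small, the cores for $T_2,T_3,T_\pm,T_0$ have lengths close to $4,5,3,0$. The rectangles they come from have lengths $5,6,4,4$. So we can parametrize each core by a smooth curve $\gamma$ of speed at most $9/10$, which is straight with speed $\delta$ near its ends. Map the rectangle by $(s,t)\mapsto\gamma(s)+\delta t\,n(s)$, where $n$ is the unit normal. For small $\delta$ these maps are embeddings with derivative of norm less than $1$. They agree with the similarities near the ports.

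The horizontal images of different pieces have disjoint interiors, except that the image of $T_0$ overlaps those of $T_\pm$ inside $V$. There the heights lie in the disjoint intervals $[\frac17,\frac67]$, $[0,\frac2{15}]$ and $[\frac{13}{15},1]$. So $f$ is injective on $B_0$.

Let $\eta=10^{-4}$, and let $B$ be obtained by thickening each piece by $\eta$ at its top and bottom. Distinct pieces over the same point are at least $1/210$ apart. The same formulas define a $C^\infty$ embedding $f$ of a neighborhood of $B$. Its derivative preserves the vertical direction, doubles it, and contracts the quotient. Therefore
\[\Lambda_0=\bigcap_{n\in\Z}f^n(B)\]
is hyperbolic, with $E^u$ vertical.

\subsection{Local maximality}
Let $B^+$ be the set of points whose forward orbit stays in $B$.

\begin{lemma}\label{lem:isolate}
We have $B^+\subset B_0$, and $\Lambda_0$ lies in the interior of $B$.
\end{lemma}

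\begin{proof}
Let $F$ be the union of the top faces of the five bands of $B_0$ and of the sets $V\times\{y\}$, where $y$ occurs in one of the chains
\[\tfrac1{15}\mapsto\tfrac2{15}\mapsto\tfrac4{15}\mapsto\tfrac8{15},\qquad \tfrac{13}{14}\mapsto\tfrac67\mapsto\tfrac57\mapsto\tfrac37\mapsto\tfrac67,\qquad1\mapsto1 .\]
The table shows that $f(F)\subset F$. The heights $\frac8{15},\frac37,1$ are the tops of the prisms. So every orbit in $F$ reaches the top boundary of $B_0$ within three steps.

Suppose $x\in B$ lies at height $e\in(0,\eta]$ above a point $x_0$ on the top boundary of $B_0$. Then $x_0\in F$. As long as the orbit of $x$ stays in $B$ and $2^ne\le16\eta$, the point $f^nx$ lies at height $2^ne$ above $f^nx_0$. There is an $n$ with $\eta<2^ne\le16\eta$ for which $f^nx_0$ is on the top boundary. Since $17\eta<1/210$, the orbit of $x$ has left $B$ by that time. The bottom boundary is symmetric, so $B^+\subset B_0$.

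Under $f$, the heights in $V\times\R$ evolve by
\[(\tfrac1{15},\tfrac1{14})\to(\tfrac2{15},\tfrac17)\to(\tfrac4{15},\tfrac27)\to(\tfrac8{15},\tfrac47),\]
and the last interval misses $B_0$. So $B^+$ avoids these intervals and their mirror images.

Now let $x\in\Lambda_0$. Then $x\in B_0\cap f(B_0)$. So $x$ is not on the top or bottom of $B$, and it does not lie over the boundary of $\Omega$. It remains to see that if $x$ lies over a port, then a band is attached at its height. Over $a_2$ and $a_3$, the set $f(B_0)$ has heights in $[0,\frac4{15}]$ and $[0,\frac2{15}]$, where $T_2$ and $T_3$ are attached. Over $a_1$ it has heights in $[0,\frac8{15}]$. Removing $(\frac1{15},\frac1{14})$ and $(\frac37,\frac7{15})$ leaves exactly the heights at which $T_-,T_0,T_+$ are attached. The ports $b_i$ are symmetric.
\end{proof}

Let $z_0$ be the fixed point of the similarity $V\to H_L$. Then $p=(z_0,0)$ is fixed by $f$. Let $\Lambda$ be the piece containing $p$ in the spectral decomposition of the locally maximal set $\Lambda_0$. It is a mixing basic set, and it contains all points of $\Lambda_0$ that are homoclinic to $p$.

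\subsection{Three continua through $p$}
A \emph{sheet} is the graph of a continuous function over $V$ or over some $S_i$ that is contained in $B^+$. A \emph{net} is a finite connected union of sheets, including at least one over a rectangle, in which every sheet over a rectangle has both ends on sheets over $V$.

\begin{lemma}\label{lem:net}
For each net $Y$ there is a net $Y'$ such that $f(Y')\subset Y$, and each sheet of $Y$ over $V$ contains the image of a sheet of $Y'$ over $V$. If $Y$ contains $V\times\{0\}$, so does $Y'$.
\end{lemma}

\begin{proof}
By the proof of Lemma \ref{lem:isolate}, the heights of a sheet $Q$ over $V$ lie in one of the intervals
\[[0,\tfrac2{15}],\quad[\tfrac17,\tfrac4{15}],\quad[\tfrac27,\tfrac37],\quad[\tfrac7{15},\tfrac8{15}],\quad[\tfrac47,\tfrac57],\quad[\tfrac{11}{15},\tfrac67],\quad[\tfrac{13}{15},1].\]
If they are at most $\frac67$, the preimage of $Q$ in $V_L$ is a sheet $Q^L$. If they are at least $\frac17$, its preimage in $V_R$ is a sheet $Q^R$. If both hold, its preimage in $T_0$ is a sheet joining $Q^L$ to $Q^R$.

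Now let $Q$ be a sheet of $Y$ over $S_i$, with ends on sheets $Q_a$ and $Q_b$ over $V$. By the list above, $Q_a$ has heights at most $1-c_i$, and $Q_b$ has heights at least $c_i$. Consider the preimage of $Q_a\cup Q\cup Q_b$ in $T_2$, in $T_3$, or in $T_-\cup V_M\cup T_+$, according as $i=1,2$ or $3$. It is a sheet, or a chain of three sheets, joining $Q_a^L$ to $Q_b^R$.

The union $Y'$ of all these sheets is connected and has the stated properties.
\end{proof}

For $i=1,2,3$, consider the net
\[Y^i=(V\times\{0\})\cup(S_i\times\{0\})\cup(V\times\{c_i\}).\]
The union $Y^1\cup Y^2\cup Y^3$ is horizontal and connected, and $f$ maps it into itself. So it is contracted uniformly to $p$.

Let $Y^i_n$ be the net obtained from $Y^i$ by applying Lemma \ref{lem:net} $n$ times. The continua $f^n(Y^i_n)$ are nested. Each contains $p$ and meets $V\times\{c_i\}$. Their intersection is therefore a continuum
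\[\Gamma_i\subset Y^i\cap\Lambda_0\]
that contains $p$ and meets $V\times\{c_i\}$.

We claim that $\Gamma_i\subset\Lambda$. In a net, every sheet is within two steps of a sheet over $V$ that lies at the end $a_j$ of some rectangle. Such a sheet contains a point $(z_0,y)$ with $0\le y\le\frac8{15}$. The backward orbit $(z_0,2^{-m}y)$ of this point stays in $B$ and tends to $p$. If the net is $Y_n^i$, its forward orbit also tends to $p$, so the point lies in $\Lambda$. The images under $f^n$ of the sheets of $Y^i_n$ are horizontal, and their diameters tend to $0$ uniformly. So $\Gamma_i$ lies in the closure of $\Lambda$, which proves the claim.

\begin{proof}[Proof of Theorem \ref{thm:example}]
The stable set $\Ls(p)$ contains the three continua $\Gamma_i$. They all contain $p$, and each has a point that lies in neither of the other two. This cannot happen in a totally disconnected space, or in a space whose components are lines.

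Nor is $\Ls(p)$ open in $W^s(p)$. If it were, it would be open and closed there, and so would contain $V\times\{0\}$. But $V\times\{0\}$ is not contained in $f(B)$. By Theorem \ref{thm:3D}, $\Lambda$ is of type (c). The components of any open subset of $\Lambda$ contain branch points, so $\Lambda$ is nowhere locally the product of a totally disconnected set and a manifold.

It remains to extend $f$ to a closed manifold. Let $N\subset M$ be a handlebody containing $B\cup f(B)$ in its interior, of the form (a slight enlargement of $\Omega$) $\times$ (an interval).

The block $B$ has two slits. One lies between $V_M\cup T_-$ and $V_R\cup T_0$, and the other lies between $V_L\cup T_0$ and $V_M\cup T_+$. Each slit is a ball meeting $B$ in a disc. Filling them gives a set that meets every fiber over $\Omega$ in an interval and is a regular neighborhood of a section. On the other hand, $f(B)$ is a regular neighborhood of a graph that is isotopic to a section over a spine of $\Omega$.

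By uniqueness of regular neighborhoods \cite{RoSa}, after rounding corners, the complements of $B$ and of $f(B)$ in $N$ are collars of $\partial N$. So $f|_B$ extends to a diffeomorphism of $N$ that is a product near $\partial N$. Doubling $N$ gives the required diffeomorphism of a closed 3-manifold.
\end{proof}

\end{document}
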